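\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ED}{\operatorname{ED}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Prim}{\operatorname{Prim}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sch}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cm}{c_{\mathrm m}}
\newcommand{\sew}[1]{\mathbin{\#_{#1}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

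\begin{document}
\title{The joint law of all extremal distances and conformal radii of nested CLE loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take finitely many of the loops that surround the origin in a nested CLE$_\kappa$ in the unit disk, with $\kappa\in(8/3,4]$. We determine the joint law of their conformal radii, their extremal distances to the unit circle and all their mutual extremal distances. For one loop this law is due to Aru, Lupu and Sep\'ulveda when $\kappa=4$, and to Ang, Remy and Sun in general. The former authors observed that their description by a Brownian motion fails when two of the annuli overlap. We show that the general answer is a convergent power series whose coefficients are finite-dimensional traces in tensor products of Virasoro modules. In particular, we obtain the missing joint law for the two boundaries of a critical Brownian loop-soup cluster, and the joint law of the electrical thicknesses of two CLE loops.
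\end{abstract}

\maketitle

\section{Introduction}

Conformal loop ensembles are conformally invariant random families of loops, defined in \cite{She09,SW12} as candidates for the scaling limits of critical planar loop models. We consider CLE$_\kappa$ with $\kappa\in(8/3,4]$, whose loops are simple and disjoint. Sampling a new ensemble inside each loop, and repeating, gives the nested CLE$_\kappa$. Let $\eta_1,\eta_2,\dots$ be the loops of the nested CLE$_\kappa$ in the unit disk $\D$ that surround $0$, listed from the outside in. The basic conformal invariants of this sequence are the conformal radii $\CR(\eta_j)$ seen from $0$ and the extremal distances $\ED(\partial\D,\eta_j)$ and $\ED(\eta_i,\eta_j)$. Our normalization is $\ED(\partial\D,r\partial\D)=(2\pi)^{-1}\log(1/r)$.

The case of one loop is understood. The law of the conformal radius was found in \cite{SSW09}. For $\kappa=4$, Aru, Lupu and Sep\'ulveda \cite{ALS22} identified $-\log\CR(\eta_1)$ and $2\pi\ED(\partial\D,\eta_1)$, jointly, with the exit time of a Brownian motion from $[-\pi,\pi]$ and its last zero before that time. Ang, Remy and Sun \cite[Theorems 1.7 and 1.8]{ARS25} then treated every $\kappa$ and $j$. Set
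\begin{equation}\label{e.K}
K(h):=\frac{\sin\pi\omega}{\pi\omega}\,\frac{\pi y}{\sinh\pi y},\qquad \omega:=1-\frac\kappa4,\qquad y^2:=\kappa(h-1)-\omega^2,
\end{equation}
the first factor being $1$ when $\kappa=4$. Their result, combined with \cite{SSW09}, says that $p=e^{-4\pi\ED(\partial\D,\eta_j)}$ satisfies, for $h\ge1$,
\begin{equation}\label{e.ARS}
\E\big[\CR(\eta_j)^{2h-2}\,\big|\,p\big]=p^{h-1}K(h),\qquad
\E[p^{h-1}]=\frac1{K(h)}\Big(\frac{\cos(4\pi\omega/\kappa)}{\cosh(4\pi y/\kappa)}\Big)^j .
\end{equation}
We write $\theta$ for a random variable with $\E[e^{-2(h-1)\theta}]=K(h)$. For $\kappa=4$ it is the hitting time of $\pi$ by a Bessel 3 process started from $0$.

With two loops there are five invariants, and a new difficulty appears. For the two boundaries of a critical Brownian loop-soup cluster, Theorem 1.3 of \cite{ALS22} reads two different quadruples of them on a Brownian path. It is also shown there that the five cannot be read together in this way: the joint law of the conformal radius of the outer loop and the distance from the inner loop to $\partial\D$ is not the Brownian one, and it is left undetermined. These two quantities measure regions that overlap, with neither containing the other. In this paper we compute the joint law of all the invariants, for any number of loops and every $\kappa\in(8/3,4]$.

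Fix generations $j_1<\dots<j_n$. They may be random, provided they are independent of the CLE. Put $\ell_0:=\partial\D$, $\ell_k:=\eta_{j_k}$ and $\rho_k:=\CR(\ell_k)$. We treat the origin as an $(n+1)$-st loop and define
\[
p_{ij}:=e^{-4\pi\ED(\ell_i,\ell_j)}\quad(i<j\le n),\qquad p_{i,n+1}:=(\rho_n/\rho_i)^2,\qquad p_k:=p_{k-1,k}\quad(1\le k\le n).
\]
Given the generations, $p_1,\dots,p_n$ are independent and their laws are given by \eqref{e.ARS}. So the problem is to find the conditional law of the other $p_{ij}$.

The answer involves the Verma modules $V_{c,h}$ of the Virasoro algebra (see Section \ref{ss.vir}). Let
\[
\cm:=13-\frac{3\kappa}2-\frac{24}\kappa,\qquad c:=26-\cm,\qquad \chi_a(p):=\frac{p^a}{\prod_{m\ge1}(1-p^m)}.
\]
Here $\cm$ is the usual central charge of CLE$_\kappa$, and $c=25$ for $\kappa=4$. A tensor product $W$ of Verma modules with total central charge $c$ and lowest weight at least $1$ splits as $W=\bigoplus_HV_{c,H}\otimes\Prim_H(W)$, where $\Prim_H(W)$ is the finite-dimensional space of primary vectors of weight $H$. For a finite matrix $A$ on $W$, with diagonal blocks $A_H$ in this splitting, define
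\begin{equation}\label{e.T}
\cT(A):=\bigoplus_H K(H)\,\Id_{V_{c,H}}\otimes\tr_{V_{c,H}}(A_H).
\end{equation}

Call $(i,j)$ a \emph{chord} if $0\le i$ and $i+2\le j\le n+1$. Take a set $\cP$ of chords containing $(0,n+1)$, and real exponents $(a_{ij})_{(i,j)\in\cP}$. Attach the module $V_{c,1+a_{0,n+1}}$ to $(0,n+1)$ and the module $V_{0,a_{ij}}$ to every other chord of $\cP$. Let $W_k$, $W_k^+$ and $W_k^-$ be the tensor products over the chords with $i<k<j$, with $i=k$ and with $j=k$, respectively. Empty products equal $\C$. Then $W_{k-1}\otimes W_{k-1}^+=W_k\otimes W_k^-$, and we can define operators $M_k$ on $W_k$ by
\begin{equation}\label{e.M}
M_0:=1,\qquad M_k:=\frac1{\chi_1(p_k)}\,\cT\Big(\tr_{W_k^-}\big[p_k^{L_0}\,(M_{k-1}\otimes\Id_{W_{k-1}^+})\big]\Big).
\end{equation}
Up to a monomial factor, $M_k$ is a formal power series in $p_1,\dots,p_k$. Each coefficient is computed by linear algebra in finitely many eigenspaces of $L_0$.

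\begin{thm}\label{t.main}
Assume that $\sum_{i<k<j}a_{ij}\ge0$ for $k=1,\dots,n$. Let $\mathcal M(p_1,\dots,p_n)$ be the scalar by which $M_n$ acts on the lowest weight vector of $W_n$. This series converges absolutely on $(0,1)^n$, and almost surely
\[
\E\Big[\prod_{\substack{(i,j)\in\cP\\ j\le n}}\chi_{a_{ij}}(p_{ij})\prod_{(i,n+1)\in\cP}p_{i,n+1}^{\,a_{i,n+1}}\ \Big|\ p_1,\dots,p_n\Big]=\mathcal M(p_1,\dots,p_n).
\]
\end{thm}

This determines the joint law. Indeed, $p_{ij}\le p_{i+1}\cdots p_j$ for $j\le n$ and $p_{i,n+1}\le 1$. So, taking all chords and non-negative integer exponents, one gets all moments of a compactly supported measure, namely the conditional law weighted by the continuous positive function $\prod\chi_0(p_{ij})$.

Let us spell out the case of two loops. Given $p_1$ and $p_2$, the three remaining invariants are encoded by the non-negative variables $X,Y,Z$ defined by
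\[
e^{-2X}=\frac{p_{02}}{p_1p_2},\qquad e^{-2Y}=\frac{\rho_2^2}{\rho_1^2\,p_2},\qquad e^{-2Z}=\frac{\rho_2^2}{p_1p_2}.
\]
Take real $a,b,h$ with $h+a\ge1$ and $h+b\ge1$. Let $P_k$ be the projection of $V_{0,a}\otimes V_{c,h}$ on its summand with $H=h+a+k$, and $P'$ the projection of $V_{c,h}\otimes V_{0,b}$ on its summand with $H=h+b$. Let $w_{k,N}$ be the trace of $P'P_k$ on $\Prim_{h+a+b+N}(V_{0,a}\otimes V_{c,h}\otimes V_{0,b})$.

\begin{thm}\label{t.two}
For $n=2$, almost surely
\begin{equation}\label{e.two}
\E\big[e^{-2aX-2bY-2(h-1)Z}\chi_0(p_{02})\,\big|\,p_1,p_2\big]=K(h+b)\sum_{0\le k\le N}K(h+a+k)\,w_{k,N}\,p_1^kp_2^N .
\end{equation}
In particular, for fixed $p_1$ and as $p_2\to0$, $\E[e^{-2aX-2bY-2(h-1)Z}\mid p_1,p_2]$ equals
\begin{equation}\label{e.first}
K(h+a)K(h+b)+\frac{ab\,K(h+b)}{(h+a)(h+b)}\big(K(h+a)-p_1K(h+a+1)\big)\,p_2+O(p_2^2).
\end{equation}
With $\kappa=4$, the same holds when $\ell_1$ and $\ell_2$ are the outer and inner boundaries, with respect to $0$, of the outermost cluster surrounding $0$ in a critical Brownian loop-soup in $\D$.
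\end{thm}

For the cluster the law of $(p_1,p_2)$ is given in \cite{ALS22}, so this completes the description started there. A single Brownian path would make $X$ and $Y$ independent copies of $\theta$ with $Z=X+Y$. That is the first term of \eqref{e.first}. The error made by the Brownian description is thus of exact order $e^{-4\pi\ED(\ell_1,\ell_2)}$.

The formula is simplest in the whole plane. The electrical thickness of a loop $\ell$ around $0$ is $\vartheta(\ell):=\log(\capa(\ell)/\CR(\ell))$, where $\capa$ is the logarithmic capacity. Kenyon and Wilson asked for its law for a stationary CLE loop (see \cite{SSW09}), and Ang, Cai, Sun and Wu \cite{ACSW} showed that it is the law of $\theta$. Let $\mathsf G^N_{c,h}$ be the Gram matrix of $V_{c,h}$ at level $N$, indexed by the monomials $L_{-n_1}\cdots L_{-n_m}$ with $n_1\ge\dots\ge n_m\ge1$ and $\sum n_i=N$. Let $\mathsf S$ be the matrix, in this basis, of the map $L_{-n_1}\cdots L_{-n_m}\mapsto(-1)^mL_{-n_m}\cdots L_{-n_1}$.

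\begin{cor}\label{c.thick}
Let $\ell_1$ be a stationary CLE$_\kappa$ loop around $0$, let $\ell_2$ be the $j$-th loop around $0$ of a nested CLE$_\kappa$ inside it, and let $p=e^{-4\pi\ED(\ell_1,\ell_2)}$. For $s,t\ge0$,
\[
\E\big[e^{-2s\vartheta(\ell_1)-2t\vartheta(\ell_2)}\,\big|\,p\big]=K(1+s)K(1+t)\sum_{N\ge0}p^N\tr\Big[\mathsf S\,(\mathsf G^N_{c,1+t})^{-1}\mathsf G^N_{0,-s}\,\mathsf S\,(\mathsf G^N_{c,1+s})^{-1}\mathsf G^N_{0,-t}\Big].
\]
\end{cor}

When there is no overlap, the independence seen on the Brownian path survives for all $n$ and $\kappa$. For $i<j<k$, call $\frac12\log(p_{ij}p_{jk}/p_{ik})$ the \emph{defect} of the triangle $(i,j,k)$.

\begin{cor}\label{c.tri}
For every triangulation of the polygon with vertices $0,1,\dots,n+1$, the defects of its $n$ triangles are independent copies of $\theta$, and they are independent of $(p_1,\dots,p_n)$.
\end{cor}

The two quadruples of \cite{ALS22} correspond to the two triangulations of a square.

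\medskip

Here is the idea of the proof. The loops cut $\D$ into annuli and a disk. The configuration is described by the moduli $p_k$ and by the welding $\psi_k$ along each loop. A welding acts on Virasoro modules by an infinite matrix $U(\psi)$, as in the semigroup of annuli of Neretin and Segal \cite{Ner90,Seg04}. Every factor in Theorem \ref{t.main} is a trace or an entry of a product of such matrices, so overlapping annuli simply lead to tensor products. We prove that, given the $p_k$, the density of $(\psi_1,\dots,\psi_n)$ with respect to independent stationary weldings is one more such entry, with central charge $c$. We also prove that the entries of $U(\psi)$ satisfy Schur orthogonality relations at this central charge. Integrating out one welding then produces the map $\cT$, as integration over a compact group would.

The orthogonality relations rest on an integration by parts formula with central charge $26-\cm$, which is due to Baverez and Jego \cite{BJ25} and answers a question of Airault and Malliavin \cite{AM01}. We rederive the form we need from the conformal restriction property of the SLE loop measure \cite{Zha21,GQW25,BJ24}. The use of infinitesimal restriction to compute moments goes back to Chavez and Pickrell \cite{CP14}. To pass from the stationary loop to the disk we use the inversion invariance of Kemppainen and Werner \cite{KW16}, which plays the role that reversibility has in \cite{ALS22}. Virasoro methods were recently used in \cite{JSW26,CJSW26} for a different problem, the two-point functions of CLE in a disk. The one-loop law \eqref{e.ARS} is an input here, and we do not reprove it. We also do not obtain closed expressions for the densities.

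\medskip

Section \ref{s.prelim} contains the background on conformal maps, Virasoro modules, sewing and the stationary loop. The orthogonality relations are proved in Section \ref{s.schur}. In Section \ref{s.cond} we find the law of the loops given $p_1,\dots,p_n$, and in Section \ref{s.joint} we deduce the results above. Three deterministic lemmas are proved in the appendix.

\section{Preliminaries}\label{s.prelim}

\subsection{Pairs of univalent maps}
Let $\D^*:=\widehat\C\setminus\overline\D$. An \emph{inner map} is a univalent $f:\D\to\C$ with $f(0)=0$. An \emph{outer map} is a univalent $g:\D^*\to\widehat\C\setminus\{0\}$ with $g(\infty)=\infty$. Write
\[
f(z)=f'(0)(z+\alpha_1z^2+\alpha_2z^3+\cdots),\qquad g(z)=g'(\infty)(z+\beta_1+\beta_2z^{-1}+\cdots).
\]
By the \emph{coefficients} of $f$ and $g$ we always mean the $\alpha_k$ and $\beta_k$, and we give them weight $k$. Each is bounded by a constant depending only on $k$. The reflection $f^*(z):=1/\overline{f(1/\bar z)}$ exchanges inner and outer maps.

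A \emph{pair} $\psi=(f,g)$ consists of an inner and an outer map with disjoint images, up to multiplication of both by the same non-zero constant. Set $\lambda(\psi):=f'(0)/g'(\infty)$ and $\psi^*:=(g^*,f^*)$. Suppose that the complement of the two images contains $m\ge0$ disjoint annuli separating $0$ from $\infty$, conformally equivalent to $\{r_k<|z|<1\}$. Superadditivity of extremal distance \cite[Chapter 4]{Ahl} gives
\begin{equation}\label{e.gr}
|\lambda(\psi)|\le r_1\cdots r_m\le1.
\end{equation}
A Jordan loop $\eta$ separating $0$ from $\infty$ defines a pair by uniformizing its two sides, up to the choice of two rotations. In that case $|\lambda|=e^{-\vartheta(\eta)}$.

\subsection{Virasoro modules}\label{ss.vir}
In this subsection and the next, $c$ is an arbitrary real number. A \emph{module} is a space with operators $(L_n)_{n\in\Z}$ such that
\[
[L_m,L_n]=(m-n)L_{m+n}+\tfrac c{12}(m^3-m)\mathbf 1_{m+n=0},
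\]
on which $L_0$ is diagonalizable, with finite-dimensional eigenspaces and eigenvalues (the \emph{weights}) in $h+\Z_{\ge0}$ for some real $h$. The eigenspace of weight $h+N$ is the \emph{level} $N$. We see operators as infinite matrices with blocks indexed by levels, and call a matrix \emph{finite} if it has finitely many non-zero blocks. A vector is \emph{primary} if it is killed by all $L_n$ with $n\ge1$. On a tensor product the $L_n$ act diagonally and central charges add.

The Verma module $V_{c,h}$ is freely generated by the $L_{-n}$, $n\geq 1$, from a primary vector $e$ of weight $h$. Thus $\tr p^{L_0}=\chi_h(p)$. It carries a unique Hermitian form, linear in the second variable, with $\ip ee=1$ and $L_{-n}$ adjoint to $L_n$. For $c>1$ and $h>0$ this form is positive definite and $V_{c,h}$ is irreducible \cite{KR87}. The following consequence is standard.

\begin{lemma}\label{l.split}
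If $W$ is a module with $c>1$ and positive weights, then $W=\bigoplus_HV_{c,H}\otimes\Prim_H(W)$.
\end{lemma}

We next recall how changes of coordinate act (see \cite{Hua97}). For a vector field $\xi=\sum\xi_nz^{n+1}$ put $T(\xi):=\sum\xi_nL_n$. Write a germ of conformal map fixing $0$ as $f=f'(0)\exp(\sum_{n\ge1}\xi_nz^{n+1}\partial_z)z$. Then $\xi_n$ is a polynomial of weight $n$ in the coefficients of $f$. Given a choice of $\log f'(0)$, set
\[
U(f):=f'(0)^{L_0}\exp\Big(\sum_{n\ge1}\xi_nL_n\Big).
\]
For a germ $g$ fixing $\infty$, set $R(g):=U(g^*)^\dagger$. Here $\dagger$ conjugates scalars, reverses products and replaces $L_n$ by $L_{-n}$. The matrix $U(f)$ never raises the level and $R(g)$ never lowers it. Their diagonal parts are $f'(0)^{L_0}$ and $g'(\infty)^{-L_0}$, and their entries are holomorphic in $f$ and $g$. We have $U(f_1\circ f_2)=U(f_1)U(f_2)$ and $R(g_1\circ g_2)=R(g_2)R(g_1)$. Accordingly, for infinitesimal variations,
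\begin{equation}\label{e.der}
\dot f=\xi\circ f\ \Rightarrow\ \dot U(f)=T(\xi)U(f),\qquad \dot g=\xi\circ g\ \Rightarrow\ \dot R(g)=-R(g)T(\xi).
\end{equation}
Let $f_*\xi:=(f'\xi)\circ f^{-1}$ and let $\Sch$ be the Schwarzian derivative. For a Laurent polynomial $\xi$, the transformation rule of the stress tensor reads
\begin{align}
U(f)T(\xi)&=\Big(T(f_*\xi)+\frac c{12}\Res_0(\xi\,\Sch f)\Big)U(f),\label{e.in}\\
T(\xi)R(g)&=R(g)\Big(T(g_*\xi)+\frac c{12}\,\frac1{2\pi i}\oint\xi\,\Sch g\,dz\Big),\label{e.out}
\end{align}
where the contour is a large counterclockwise circle.

For a pair $\psi=(f,g)$ and a choice of $\log\lambda(\psi)$, define $U(\psi):=R(g)U(f)$. Each entry of $U(\psi)$ is $\lambda^h$ times a polynomial in $\lambda$ and the coefficients of $f$ and $g$. So it is at most a constant times $|\lambda|^h$. For $\psi^*$ we always use the conjugate logarithm, so that $U(\psi^*)=U(\psi)^\dagger$. On a tensor product, $U(\psi)$ is the tensor product of its actions on the factors.

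\begin{lemma}\label{l.poly}
Let $c>1$, $h>0$, and consider germs with $f'(0)=1$. The map $v\mapsto\ip e{U(f)v}$ is a bijection from the level $N$ of $V_{c,h}$ onto the polynomials of weight $N$ in the coefficients of $f$.
\end{lemma}
\begin{proof}
Both dimensions equal the number of partitions of $N$. Suppose that the polynomial vanishes. Take $U(f)=e^{s_1L_{n_1}}\cdots e^{s_mL_{n_m}}$ and differentiate. We get $\ip e{L_{n_1}\cdots L_{n_m}v}=0$ for all $n_i\ge1$, so $v=0$.
\end{proof}

\subsection{Sewing}\label{ss.sew}
Let $f$ and $g$ be an inner and an outer map with $f'(0)=g'(\infty)=1$, and let $0<|q|<1$. Glue $\widehat\C\setminus f(\{|z|\le|q|\})$ to $\widehat\C\setminus g(\{|z|\ge1/|q|\})$ by identifying $f(qz)$ with $g(z)$ for $1<|z|<1/|q|$. We call this annulus the \emph{neck}. The result is a sphere. Uniformizing it gives univalent maps $G$ on the first piece and $F$ on the second, with
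\begin{equation}\label{e.neck}
F(g(z))=G(f(qz)),\qquad F(0)=0,\qquad G(w)=w+O(1)\text{ at }\infty.
\end{equation}

A function of some maps and of $q\in\D^d$ is called \emph{tame} if it is holomorphic in $q$ and bounded on compact subsets of $\D^d$, uniformly in the maps. By Cauchy's estimates, its Taylor series converges absolutely, uniformly in the maps. It can therefore be integrated term by term against a finite measure.

The next identity is the sewing formula of \cite{Hua97}. Since we need uniform bounds, we prove it in the appendix.

\begin{lemma}\label{l.sew}
There are functions $\Lambda$ and $\Gamma$ of $(f,g,q)$ such that $F'(0)=qe^\Lambda$ and, in every module,
\begin{equation}\label{e.sew}
U(f)\,q^{L_0}R(g)=e^{c\Gamma}R(G)\,U(F).
\end{equation}
This means that, after division by $q^h$, each entry on the left is the Taylor series of the entry on the right. The functions $\Lambda$, $\Gamma$ and the coefficients of $F$ and $G$ are tame and vanish at $q=0$. Their Taylor coefficients are polynomials in the coefficients of $f$ and $g$.
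\end{lemma}

Given pairs $\psi_1=(f_1,g_1)$ and $\psi_2=(f_2,g_2)$, normalized by $f_1'(0)=g_2'(\infty)=1$, apply this to $f_1$ and $g_2$ and set $\psi_1\sew q\psi_2:=(F\circ f_2,G\circ g_1)$. This operation is associative, because the order in which necks are glued does not matter. By induction, the lemma shows that $\psi=\psi_1\sew{q_1}\cdots\sew{q_{m-1}}\psi_m$ satisfies
\begin{equation}\label{e.chain}
\lambda(\psi)=e^\Lambda\prod_k\lambda(\psi_k)\prod_kq_k,\qquad U(\psi_1)\,q_1^{L_0}\cdots q_{m-1}^{L_0}\,U(\psi_m)=e^{c\Gamma}U(\psi).
\end{equation}
Here $\Lambda$, $\Gamma$ and the coefficients of $\psi$ are tame, and $\Lambda$ and $\Gamma$ vanish at the origin and do not depend on the module. Joint holomorphy in the $q_k$ comes from the last sentence of the lemma and the uniform bounds.

We also need the trace at central charge $0$. The number $Q$ below describes the torus obtained by sewing $\psi$ to itself, as in \cite{Seg04}.

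\begin{lemma}\label{l.trace}
Let $\psi^{(m)}:=\psi\sew q\cdots\sew q\psi$, with $m$ factors. The limit $Q:=\lim_m\lambda(\psi^{(m+1)})/\lambda(\psi^{(m)})$ exists and $|Q|\le|q|$. Moreover $Q=\lambda(\psi)\,q\,e^{\Lambda_\infty}$, where $\Lambda_\infty$ is tame, vanishes at $q=0$, and has Taylor coefficients that are polynomials in $\lambda(\psi)$ and the coefficients of $\psi$. For every real $a$, in the same sense as in \eqref{e.sew},
\[
\tr_{V_{0,a}}\big[U(\psi)\,q^{L_0}\big]=\chi_a(Q).
\]
\end{lemma}

\subsection{The stationary CLE loop}
From now on $c=26-\cm$. Consider the nested CLE$_\kappa$ in the whole plane \cite{KW16}, and let $\mu$ be the intensity measure of its loops that surround $0$. It is scale invariant, and we normalize it so that $\log\CR$ is distributed according to Lebesgue measure. We attach maps $f$ and $g$ to the two sides of the loop, with independent uniform rotations. Let $\nu$ be the resulting probability law of the pair $\psi$. Thus
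\begin{equation}\label{e.shape}
\int\Theta(\psi)\,\zeta(\log\CR)\,d\mu=\int\Theta\,d\nu\,\int_{\mathbb R}\zeta
\end{equation}
for bounded $\Theta$ and integrable $\zeta$. By scale invariance, $\CR$ can be replaced here by any positive quantity that scales linearly. A \emph{stationary loop} is a loop whose pair has law $\nu$. We use the following known facts.

\begin{thm}\label{t.known}
\begin{enumerate}
\item \textup{(\cite{KW16})} Sample $\eta$ from $\mu$, and let $\eta'$ be the $j$-th loop around $0$ of a nested CLE$_\kappa$ inside $\eta$. The resulting measure on $(\eta,\eta')$ is invariant under $z\mapsto1/\bar z$ followed by the exchange of the two loops. The measure $\mu$ is invariant under $z\mapsto1/\bar z$, so $\nu$ is invariant under $\psi\mapsto\psi^*$.
\item \textup{(\cite[Theorems 1.1 and 1.3]{ACSW})} The measure $\mu$ is a multiple of Zhan's SLE$_\kappa$ loop measure restricted to loops around $0$, and $\int|\lambda|^{2h-2}d\nu=K(h)$ for $h\ge1$.
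\item \textup{(\cite{Zha21,GQW25}, see also \cite{BJ24})} Let $(\Xi_s)$ be the flow of $\xi(w)=tw^{1-k}$, where $k\ge1$ and $t\in\C$, and let $f_s$ be an inner map of $\Xi_s(\eta)$. Fix $r>0$. For small $s$, on the loops at distance more than $r$ from $0$,
\[
\frac{d(\mu\circ\Xi_s)}{d\mu}(\eta)=\exp\Big(-\frac{\cm}6\int_0^s\Re\Res_0\big(\xi\,\Sch(f_u^{-1})\big)\,du\Big).
\]
\end{enumerate}
\end{thm}

Part (1) is the inversion invariance of the whole-plane CLE, applied to the intensity of couples of loops that are $j$ generations apart. In part (3), the conformal restriction property of \cite{Zha21} expresses the density through Brownian loop masses. Its logarithmic derivative is the infinitesimal restriction formula of \cite{GQW25}. For a Beltrami differential $\beta$ supported inside the loop this derivative is $-\frac{\cm}{6\pi}\Re\int\beta\,\Sch(f^{-1})$, and Stokes' formula turns it into the residue above.

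\section{Explicit orthogonality relations for the stationary loop}\label{s.schur}

Let $\hat\nu:=|\lambda|^{-2}\nu$. In this section we show that $\hat\nu$ behaves like a Haar measure for the modules $V_{c,h}$.

\begin{thm}\label{t.schur}
Let $h,h'\ge1$ with $h-h'\in\Z$. For $u,v\in V_{c,h}$ and $u',v'\in V_{c,h'}$,
\begin{equation}\label{e.schur}
\int\overline{\ip{u'}{U(\psi)v'}}\,\ip u{U(\psi)v}\,\hat\nu(d\psi)=\mathbf 1_{h=h'}\,K(h)\,\ip u{u'}\ip{v'}v .
\end{equation}
Consequently, if $W$ is a module of central charge $c$ with weights at least $1$, and $A$ is a finite matrix on $W$, then entry by entry
\begin{equation}\label{e.twirl}
\int U(\psi^*)\,A\,U(\psi)\,\hat\nu(d\psi)=\cT(A).
\end{equation}
\end{thm}

The integrand in \eqref{e.schur} does not depend on the choice of $\log\lambda$, and it is $O(|\lambda|^2)$. The first three steps below are a version of the integration by parts of \cite{BJ25}.

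\begin{proof}
Fix $u$ and $u'$, and denote the left side of \eqref{e.schur} by $B(v',v)$. Write $m(v):=\ip u{U(\psi)v}$, $m'(v'):=\ip{u'}{U(\psi)v'}$ and $a:=f'(0)$.

\emph{Step 1: moving the loop.} Move the loop along the vector field $tw^{1-k}$. The outer map varies by $\dot g=tg^{1-k}$. Let $\sum_{l=1}^ky_lz^{1-l}$ be the part of $f^{1-k}/f'$ with non-positive powers of $z$. By Goluzin's variational formula \cite[Chapter III, \S3]{Gol}, which needs no regularity of the loop, the inner map varies, up to a rotation of $\D$, by
\begin{equation}\label{e.gol}
\dot f=t\Big(f^{1-k}-f'\sum_ly_lz^{1-l}\Big)+\bar t\,f'\sum_l\bar y_lz^{1+l}.
\end{equation}
For a function $\Theta$ of $(f,g)$, let $\delta_k\Theta$ be the coefficient of $t$ in the corresponding variation. The derivation $\delta_k$ commutes with rotations of $\D$ and $\D^*$. Apply Theorem \ref{t.known} (3) to the average of $\Theta$ over these rotations and differentiate at $s=0$. This gives
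\begin{equation}\label{e.ibp}
\int\delta_k\Theta\,d\mu=\frac{\cm}{12}\int\Theta\,\Res_0\big(w^{1-k}\Sch(f^{-1})\big)\,d\mu .
\end{equation}
We use this when $\Theta$ is the product of a polynomial in $a,\alpha_1$ and of
\[
\Theta_0:=\zeta(\log|a|)\,|\lambda|^{-2}\,\overline{m'(v')}\,m(v),
\]
where $\zeta$ is smooth, has compact support and has integral $1$. The support of $\Theta$ has finite $\mu$-mass, and by Koebe's theorem its loops stay at a fixed positive distance from $0$. On it $a^{\pm1}$, $1/g'(\infty)$ and each coefficient are bounded. Hence $\Theta$ and its derivative along the flow are bounded, which justifies the differentiation.

\emph{Step 2: the action of $L_{\pm n}$.} Let $n\in\{1,2\}$ and $\sigma_n:=\Res_0(z^{1-n}\Sch f)$. Expand
\[
f_*(z^{1-n})=\xi_-+\xi_+,\qquad \xi_-=\sum_{k=1}^nt_kw^{1-k},\qquad\xi_+=t_0w+O(w^2),
\]
where the $t_k$ are functions of $f$. Put $\mathcal D:=\sum_{k=1}^nt_k\delta_k$. The part of $(\xi_-\circ f)/f'$ with non-positive powers is $z^{1-n}$. So by \eqref{e.gol}, $\mathcal D$ acts on holomorphic functions of $(f,g)$ by the variation $\dot f=-\xi_+\circ f$, $\dot g=\xi_-\circ g$. On their conjugates it acts by the conjugate of the variation $\dot f=z^{1+n}f'$, $\dot g=0$. From \eqref{e.der} and \eqref{e.in} we get
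\[
\mathcal D\,m(v)=-m(L_{-n}v)+\frac c{12}\sigma_n\,m(v),\qquad \mathcal D\,\overline{m'(v')}=\overline{m'(L_nv')}.
\]
Also $\mathcal Da=-t_0a$ and $\mathcal D\bar a=0$, while $g'(\infty)$ does not move. Hence $\mathcal D|\lambda|^{-2}=t_0|\lambda|^{-2}$. The term in which $\mathcal D$ falls on $\zeta$ integrates to zero by \eqref{e.shape}, because $t_0$ is scale invariant and $\int\zeta'=0$. Finally, the chain rule for $\Sch$ gives $\Res_0(\xi_-\Sch(f^{-1}))=-\sigma_n$. Apply \eqref{e.ibp} to $t_k\Theta_0$ and sum over $k$. We obtain
\begin{equation}\label{e.defect}
B(L_nv',v)-B(v',L_{-n}v)=-\int\Theta_0\Big(\frac{c+\cm}{12}\,\sigma_n+t_0+\sum_{k=1}^n\delta_kt_k\Big)d\mu .
\end{equation}

\emph{Step 3: the bracket vanishes.} By \eqref{e.gol}, $\delta_1f=1-f'/a$. So $\delta_1a=-2\alpha_1$ and $\delta_1(a\alpha_1)=-3\alpha_2$.

For $n=1$ we have $\sigma_1=0$, $t_1=a$ and $t_0=2\alpha_1$, and the bracket is zero.

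For $n=2$ we have $\sigma_2=6(\alpha_2-\alpha_1^2)$, $t_2=a^2$, $t_1=3a\alpha_1$ and $t_0=4\alpha_2-\alpha_1^2$. The relation $\mathcal Da=-t_0a$ gives $a\,\delta_2a=7\alpha_1^2-4\alpha_2$. Therefore
\[
t_0+\delta_1t_1+\delta_2t_2=(4\alpha_2-\alpha_1^2)-9\alpha_2+2(7\alpha_1^2-4\alpha_2)=-13(\alpha_2-\alpha_1^2)=-\frac{26}{12}\sigma_2 .
\]
As $c+\cm=26$, the bracket is again zero.

\emph{Step 4: conclusion.} We have shown that $B(L_nv',v)=B(v',L_{-n}v)$ for $n=1,2$. Exchanging the two modules and conjugating gives $n=-1,-2$, and commutators give all $n\in\Z$.

Suppose that $h>h'$. By the case $n=0$, $B(v',e)=0$ for eigenvectors $v'$ of weight other than $h$. A vector $v'$ of weight $h$ is a sum of vectors $L_{-n}v''$ with $n\ge1$, so again $B(v',e)=0$. Since $e$ generates $V_{c,h}$, we get $B=0$. The case $h<h'$ is symmetric.

If $h=h'$, the same argument gives $B(v',v)=B(e,e)\ip{v'}v$. When $u=u'=e$ we have $B(e,e)=\int|\lambda|^{2h}d\hat\nu=K(h)$. For general $u,u'$, this special case and the symmetry $\psi\mapsto\psi^*$ give
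\[
B(e,e)=\int\overline{\ip e{U(\psi^*)u}}\,\ip e{U(\psi^*)u'}\,d\hat\nu=K(h)\ip u{u'}.
\]
This proves \eqref{e.schur}. By Lemma \ref{l.split} and linearity, it suffices to check \eqref{e.twirl} for a rank one matrix $A=u'\ip u{\cdot}$ between two Verma summands of $W$. That case is \eqref{e.schur}.
\end{proof}

\section{The conditional laws given the consecutive distances}\label{s.cond}

\subsection{A characterization for one loop}
Let $p\in(0,1)$. Consider a random inner map $\varphi:\D\to\D$ whose law is invariant under $\varphi\mapsto e^{it}\varphi$ for real $t$, and which satisfies
\begin{equation}\label{e.key}
\E\big[|\varphi'(0)|^{-2}\ip{U(\varphi)u}{U(\varphi)v}\big]=p^{h-1}K(h)\ip uv
\end{equation}
for all integers $h\ge1$ and all $u,v\in V_{c,h}$.

\begin{lemma}\label{l.unique}
At most one law has these two properties.
\end{lemma}
We denote it by $\pi_p$. Its existence for every $p$ will follow from Proposition \ref{p.structure}.

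\begin{proof}
Write $\varphi=\varphi'(0)\tilde\varphi$, and let $\Pi_N$ be the projection on level $N$. For $u$ and $v$ of levels $k$ and $k'$, the integrand in \eqref{e.key} is
\[
\sum_{N\le k\wedge k'}|\varphi'(0)|^{2(h+N)-2}\ip{\Pi_NU(\tilde\varphi)u}{\Pi_NU(\tilde\varphi)v}.
\]
The coordinates of $\Pi_NU(\tilde\varphi)u$ are polynomials of weight $k-N$ in the coefficients of $\varphi$. By Lemma \ref{l.poly}, the term $N=0$ is $|\varphi'(0)|^{2h-2}\overline{P_1}P_2$, where $P_1$ and $P_2$ are arbitrary polynomials of weights $k$ and $k'$. By induction on $k+k'$, simultaneously for all $h$, \eqref{e.key} determines the expectations of all such terms. These are the joint moments of $|\varphi'(0)|^2$ and the coefficients of $\varphi$, which are bounded variables. So their joint law is determined. By rotation invariance, the argument of $\varphi'(0)$ is uniform and independent of them.
\end{proof}

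\begin{prop}\label{p.one}
Fix $j\ge1$. Let $\varphi$ map $\D$ onto the inside of $\eta_j$, with $\varphi(0)=0$ and an independent uniform argument for $\varphi'(0)$. Given $p=e^{-4\pi\ED(\partial\D,\eta_j)}$, the law of $\varphi$ is $\pi_p$.
\end{prop}

The proof extends an observation of \cite{KW16}: inversion invariance is not affected by conditioning on the modulus of the annulus between two loops.

\begin{proof}
Rotation invariance is clear. Sample $\eta$ from $\mu$, with maps $\psi=(f,g)$, and take $\varphi$ independent. Then $\tilde f:=f\circ\varphi$ is an inner map of the loop $\eta'$ of Theorem \ref{t.known} (1), with uniform rotation. Complete it to a pair $\psi'$ for $\eta'$. For a bounded function $\beta$, consider
\[
I:=\beta(p)\,\capa(\eta)^{2-2h}\,|\tilde f'(0)|^{-2}\,\overline{\ip e{U(\tilde f)u}}\,\ip e{U(\tilde f)v}.
\]
It is bounded and scale invariant. We compute its average modulo scaling, in the sense of \eqref{e.shape}, in two ways.

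First, since $\ip e{U(\psi)v}=g'(\infty)^{-h}\ip e{U(f)v}$ and $|g'(\infty)|=\capa(\eta)$,
\[
I=\beta(p)\,|\varphi'(0)|^{-2}\,|\lambda(\psi)|^{-2}\,\overline{\ip e{U(\psi)U(\varphi)u}}\,\ip e{U(\psi)U(\varphi)v}.
\]
By Theorem \ref{t.schur}, the average is $K(h)\,\E[\beta(p)|\varphi'(0)|^{-2}\ip{U(\varphi)u}{U(\varphi)v}]$.

Second,
\[
I=\beta(p)\Big(\frac{\capa(\eta')}{\capa(\eta)}\Big)^{2h-2}|\lambda(\psi')|^{-2}\,\overline{\ip e{U(\psi')u}}\,\ip e{U(\psi')v}.
\]
By Theorem \ref{t.known} (1), we may sample $\eta'$ from $\mu$ and then $\eta$ from a nested CLE$_\kappa$ outside $\eta'$. Thus $(p,\capa(\eta')/\capa(\eta))$ is independent of $\psi'$ and has the law of $(p,|\varphi'(0)|)$. So the average is also $K(h)\ip uv\,\E[\beta(p)|\varphi'(0)|^{2h-2}]$.

Compare the two expressions and use \eqref{e.ARS}. We find that \eqref{e.key} holds conditionally on $p$, almost surely for all integers $h$ and all basis vectors $u,v$.
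\end{proof}

\subsection{Gluing the loops from their weldings}\label{ss.glue}
Fix $p_1,\dots,p_n\in(0,1)$ and put $q_k:=\sqrt{p_k}$. Let $\psi_1,\dots,\psi_n$ be pairs that come from Jordan loops. For $0\le k<n$, consider the sphere of
\begin{equation}\label{e.double}
\psi_n^*\sew{q_n}\cdots\sew{q_{k+2}}\psi_{k+1}^*\sew{p_{k+1}}\psi_{k+1}\sew{q_{k+2}}\cdots\sew{q_n}\psi_n .
\end{equation}
It is symmetric about the middle circle of the central neck. Let $\Delta_k$ be the half that contains $0$, and let $\Delta_n:=\D$. The disk $\Delta_k$ consists of round annuli with ratios $q_{k+1},\dots,q_n$ and a copy of $\D$, separated by conformal copies of the Jordan loops. The inside of the first of these loops is $\Delta_{k+1}$.

For $k<n$, identify $\Delta_k$ conformally with $\D$, fixing $0$, with an independent uniform rotation. The inclusion $\Delta_k\subset\Delta_{k-1}$ becomes an inner map $\varphi_k:\D\to\D$. Put $\Phi_k:=\varphi_{k+1}\circ\dots\circ\varphi_n$. In $\Delta_0=\D$ we have obtained $n$ nested loops, with $p_{k-1,k}=p_k$. We use the notation $\ell_k$ and $p_{ij}$ of the introduction for them.

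On any module, let $A_k:=q_{k+1}^{L_0}U(\psi_{k+1})\cdots q_n^{L_0}U(\psi_n)$ and $A_n:=\Id$. The pair \eqref{e.double} equals $(\Phi_k,\Phi_k^*)$. So on a module of central charge $c'$, \eqref{e.chain} gives
\begin{equation}\label{e.disk}
A_k^\dagger A_k=e^{c'\Gamma_k}\,U(\Phi_k)^\dagger U(\Phi_k),\qquad\text{and on }V_{c',h},\quad\ip e{A_k^\dagger A_ke}=e^{c'\Gamma_k}\,p_{k,n+1}^{\,h}.
\end{equation}
No phase appears here. Indeed, the value of $\lambda$ for \eqref{e.double} is $|\Phi_k'(0)|^2>0$ for all positive $q$'s, so $\Lambda$ is real by continuity. The last entry in \eqref{e.disk} is real for every $c'$, so $\Gamma_k$ is real too.

\begin{lemma}\label{l.annulus}
For a chord $(i,j)$ with $j\le n$, let $A_{ij}:=q_{i+1}^{L_0}U(\psi_{i+1})\cdots U(\psi_{j-1})\,q_j^{L_0}$. Then
\[
\tr_{V_{0,a}}\big[A_{ij}^\dagger A_{ij}\big]=\chi_a(p_{ij}).
\]
After division by $\prod_{i<k<j}|\lambda(\psi_k)|^{2a}\prod_{i<k\le j}p_k^a$, the left side is the Taylor series of a tame function of $(q_{i+1},\dots,q_j)$.
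\end{lemma}
\begin{proof}
Apply \eqref{e.chain} and Lemma \ref{l.trace} with $q=p_j$ and
\[
\psi=\psi_{j-1}^*\sew{q_{j-1}}\cdots\sew{q_{i+2}}\psi_{i+1}^*\sew{p_{i+1}}\psi_{i+1}\sew{q_{i+2}}\cdots\sew{q_{j-1}}\psi_{j-1}.
\]
This gives the tameness and shows that the trace is $\chi_a(Q)$. Each $\psi^{(m)}$ is symmetric like \eqref{e.double}. So, as above, $Q>0$ and the logarithm defining $Q^a$ is real.

It remains to show that $Q=p_{ij}$. Write $\psi^{(m)}=(f,g)$. The annulus between $f(q_j\partial\D)$ and $g(q_j^{-1}\partial\D)$ consists of $2m$ copies of the annulus between $\ell_i$ and $\ell_j$, each the mirror image of the previous one. By Schwarz reflection it is conformally equivalent to $\{p_{ij}^m<|z|<1\}$. The sphere is recovered by closing this round annulus with two disks, through analytic identifications that do not depend on $m$, up to rotations. In other words, $(f(q_j\,\cdot),g(\cdot/q_j))$ is obtained by sewing two fixed pairs with a parameter of modulus $p_{ij}^m$. By \eqref{e.chain}, $\lambda(\psi^{(m)})$ stays within a constant factor of $p_{ij}^m$. Hence $Q=p_{ij}$.
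\end{proof}

\subsection{The law of the weldings}
Let $\mathcal Z_k:=\ip e{A_k^\dagger A_ke}$, computed in $V_{c,1}$. By \eqref{e.disk}, $\mathcal Z_k=e^{c\Gamma_k}|\Phi_k'(0)|^2>0$. Define
\begin{equation}\label{e.Q}
\Q(d\psi_1,\dots,d\psi_n):=\frac{\mathcal Z_0}{\chi_1(p_1)\cdots\chi_1(p_n)}\,\hat\nu(d\psi_1)\cdots\hat\nu(d\psi_n).
\end{equation}

\begin{prop}\label{p.structure}
The measure $\Q$ is a probability. Under $\Q$, the maps $\varphi_1,\dots,\varphi_n$ are independent, with laws $\pi_{p_1},\dots,\pi_{p_n}$. Consequently the loops glued under $\Q$ have the conditional law of the CLE loops $(\ell_1,\dots,\ell_n)$ given $(p_1,\dots,p_n)$.
\end{prop}

This is a counterpart, without any field, of the welding of quantum annuli used in \cite{ACSW,ARS25} for $\kappa<4$.

\begin{proof}
Let $h\ge1$ and $u,v\in V_{c,h}$. We have $A_0^\dagger A_0=A_1^\dagger U(\psi_1^*)\,p_1^{L_0}\,U(\psi_1)A_1$. As a function of $\psi_1$, each entry is $|\lambda(\psi_1)|^{2h}$ times a uniformly convergent series. So we may apply \eqref{e.twirl} term by term. Since $\cT(p_1^{L_0})=K(h)\chi_h(p_1)\Id$ on $V_{c,h}$,
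\begin{equation}\label{e.step}
\int\ip u{A_0^\dagger A_0v}\,\hat\nu(d\psi_1)=K(h)\chi_h(p_1)\ip u{A_1^\dagger A_1v}.
\end{equation}
For $h=1$ and $u=v=e$ this reads $\int\mathcal Z_0\,\hat\nu(d\psi_1)=\chi_1(p_1)\mathcal Z_1$. So the marginal of $(\psi_2,\dots,\psi_n)$ is the measure \eqref{e.Q} for $(p_2,\dots,p_n)$, and $\Q$ is a probability by induction.

Let $\mathcal F$ be generated by $\psi_2,\dots,\psi_n$ and the rotations chosen for $\Delta_1,\dots,\Delta_{n-1}$. Given $\mathcal F$, the pair $\psi_1$ has density $\mathcal Z_0/(\chi_1(p_1)\mathcal Z_1)$ with respect to $\hat\nu$. The function $\Gamma_k$ does not depend on $h$, so \eqref{e.disk} gives
\begin{equation}\label{e.ratio}
|\Phi_k'(0)|^{-2}\ip{U(\Phi_k)u}{U(\Phi_k)v}=\ip u{A_k^\dagger A_kv}/\mathcal Z_k .
\end{equation}
Dividing \eqref{e.step} by $\chi_1(p_1)\mathcal Z_1$, we therefore get
\[
\E_\Q\big[|\Phi_0'(0)|^{-2}\ip{U(\Phi_0)u}{U(\Phi_0)v}\,\big|\,\mathcal F\big]=p_1^{h-1}K(h)\,|\Phi_1'(0)|^{-2}\ip{U(\Phi_1)u}{U(\Phi_1)v}.
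\]
Now $\Phi_0=\varphi_1\circ\Phi_1$, and $U(\Phi_1)$ is $\mathcal F$-measurable and invertible. So $\varphi_1$ satisfies \eqref{e.key} conditionally on $\mathcal F$. Its conditional law is rotation invariant by construction. By Lemma \ref{l.unique}, $\varphi_1$ has law $\pi_{p_1}$ and is independent of $\mathcal F$, hence of $\varphi_2,\dots,\varphi_n$. The second assertion follows by induction.

For the CLE, condition on the generations and uniformize the inside of each $\ell_k$ with an independent uniform rotation. By the iterative construction of the nested CLE, the inclusions of these domains in one another are independent maps of the kind considered in Proposition \ref{p.one}. Given $p_1,\dots,p_n$, they thus have the law $\pi_{p_1}\otimes\dots\otimes\pi_{p_n}$. These maps determine the loops, and their law does not depend on the generations.
\end{proof}

\section{The joint laws}\label{s.joint}

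\subsection{Proof of Theorem \ref{t.main}}\label{ss.main}
By Proposition \ref{p.structure}, the conditional expectation is the integral of
\begin{equation}\label{e.integrand}
\mathcal Z_0\prod_{\substack{(i,j)\in\cP\\ j\le n}}\chi_{a_{ij}}(p_{ij})\prod_{(i,n+1)\in\cP}p_{i,n+1}^{\,a_{i,n+1}}
\end{equation}
against $\hat\nu^{\otimes n}$, divided by $\prod_k\chi_1(p_k)$. Each chord contributes one factor, which we compute in the module attached to that chord.
\begin{itemize}
\item For $j\le n$, the factor $\chi_{a_{ij}}(p_{ij})$ is $\tr[A_{ij}^\dagger A_{ij}]$, by Lemma \ref{l.annulus}.
\item For $i\ge1$, the factor $p_{i,n+1}^{\,a_{i,n+1}}$ is $\ip e{A_i^\dagger A_ie}$, by \eqref{e.disk} with $c'=0$.
\item The factor $\mathcal Z_0\,p_{0,n+1}^{\,a_{0,n+1}}$ is $\ip e{A_0^\dagger A_0e}$, by \eqref{e.disk} with $c'=c$ and $h=1+a_{0,n+1}$.
\end{itemize}
Put $s_k:=\sum_{i<k<j}a_{ij}$. By \eqref{e.chain} and Lemma \ref{l.annulus}, \eqref{e.integrand} is the product of $\prod_k|\lambda(\psi_k)|^{2+2s_k}$, a monomial in the $q_k$, and a tame function. As $s_k\ge0$, the measures $|\lambda|^{2+2s_k}\hat\nu$ are finite. So we may multiply the series and integrate term by term, and the result converges absolutely for $(q_1,\dots,q_n)\in(0,1)^n$.

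The rest is a computation with formal series. Define matrices $J_k$ on $W_k$ by $J_0:=1$ and
\[
J_k:=U(\psi_k^*)\,\tr_{W_k^-}\big[q_k^{L_0}(J_{k-1}\otimes\Id_{W_{k-1}^+})\,q_k^{L_0}\big]\,U(\psi_k).
\]
Both $U(\psi_k)$ and $q_k^{L_0}$ factor over tensor products. So the module of a chord $(i,j)$ enters the recursion at step $i+1$, is acted on by $\psi_k$ exactly when $i<k<j$, and is traced out at step $j$ if $j\le n$. It follows that \eqref{e.integrand} is the diagonal entry of $J_n$ at the lowest weight vector of $W_n$.

We claim that
\begin{equation}\label{e.JM}
\int J_k\,d\hat\nu^{\otimes k}=\chi_1(p_1)\cdots\chi_1(p_k)\,M_k .
\end{equation}
Assume this for $k-1$, and integrate $J_k$ first over $\psi_1,\dots,\psi_{k-1}$. This replaces $J_{k-1}$ by a multiple of $M_{k-1}$. By \eqref{e.T}, $M_{k-1}$ commutes with $L_0$, so the two factors $q_k^{L_0}$ combine into $p_k^{L_0}$. Each coefficient of the partial trace is a finite matrix on $W_k$. The module $W_k$ has central charge $c$ and lowest weight $1+s_k\ge1$. So by \eqref{e.twirl}, integrating over $\psi_k$ applies $\cT$. In view of \eqref{e.M}, this proves \eqref{e.JM}, and the case $k=n$ is the theorem. \qed

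\subsection{Proof of Theorem \ref{t.two}}
Take the chords $(0,2)$, $(1,3)$ and $(0,3)$, with exponents $a$, $b$ and $h-1$. Then $W_1=V_{0,a}\otimes V_{c,h}$ and $W_1^-=\C$, so
\begin{equation}\label{e.M1}
M_1=\sum_{k\ge0}K(h+a+k)\,p_1^{h+a+k-1}P_k .
\end{equation}
Next $W_2=V_{c,h}\otimes V_{0,b}$ and $W_2^-=V_{0,a}$. With $W:=V_{0,a}\otimes V_{c,h}\otimes V_{0,b}$,
\[
\mathcal M=\frac{K(h+b)}{\chi_1(p_2)}\tr_W\big[P'\,p_2^{L_0}M_1\big].
\]
The operators $P'$ and $P_k$ commute with the diagonal action on $W$. By Lemma \ref{l.split},
\[
\tr_W\big[P'\,p_2^{L_0}P_k\big]=\sum_Nw_{k,N}\,\chi_{h+a+b+N}(p_2).
\]
We have $w_{k,N}=0$ for $k>N$, because $P_k$ vanishes below level $k$. Dividing by $p_1^{h+a-1}p_2^{h+a+b-1}$ gives \eqref{e.two}.

\begin{lemma}\label{l.w}
The sum $\sum_kw_{k,N}$ is the number of partitions of $N$, and
\[
w_{0,N}=\tr\Big[\mathsf S\,(\mathsf G^N_{c,h+b})^{-1}\mathsf G^N_{0,b}\,\mathsf S\,(\mathsf G^N_{c,h+a})^{-1}\mathsf G^N_{0,a}\Big].
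\]
\end{lemma}
\begin{proof}
By Lemma \ref{l.split}, the primary vectors of $W$ may be identified with $W/\sum_{n\ge1}L_{-n}W$, compatibly with $P'$ and $P_k$. Denote classes in this quotient by square brackets. Moving some $L_{-n}$ from one group of tensor factors to the complementary group changes the sign of a class. So moving a combination $x$ of monomials in the $L_{-n}$ replaces it by $\mathsf Sx$. The image of $P'$ is the quotient of $V_{0,a}\otimes V_{c,h+b}$. At level $N$ it is spanned by the classes $[xe\otimes e\otimes e]$ with $x$ of degree $N$. By comparison of characters, its dimension is the number of partitions of $N$. This proves the first claim, and shows that $x$ parametrizes this image bijectively.

Write $P_0(xe\otimes e)=x'(e\otimes e)$, with $x'$ acting diagonally. For a monomial $x''$ of degree $N$, the coefficient of $e\otimes e$ in $(x'')^\dagger w$ depends only on $P_0w$. Taking $w=xe\otimes e$ gives $\mathsf G^N_{c,h+a}\,x'=\mathsf G^N_{0,a}\,x$. Hence
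\[
P_0[xe\otimes e\otimes e]=\big[e\otimes e\otimes\big(\mathsf S(\mathsf G^N_{c,h+a})^{-1}\mathsf G^N_{0,a}\,x\big)e\big].
\]
In the same way,
\[
P'[e\otimes e\otimes xe]=\big[\big(\mathsf S(\mathsf G^N_{c,h+b})^{-1}\mathsf G^N_{0,b}\,x\big)e\otimes e\otimes e\big].
\]
The trace of $P'P_0$ is the trace of its restriction to the image of $P'$, which is the composition of these two maps.
\end{proof}

At level $1$ we have $\mathsf G^1_{c,h}=2h$ and $\mathsf S=-1$. Thus
\[
w_{0,0}=1,\qquad w_{0,1}=\frac{ab}{(h+a)(h+b)},\qquad w_{1,1}=1-w_{0,1}.
\]
Since $p_{02}=p_1p_2e^{-2X}\le p_2$, we have $(1-p_1p_2e^{-2X})\chi_0(p_{02})=1+O(p_2^2)$. Applying \eqref{e.two} with $a$ and with $a+1$ now gives \eqref{e.first}.

It remains to treat the loop-soup. Couple the nested CLE$_4$ with a Gaussian free field. The heights of $\eta_1,\eta_2,\dots$ form a multiple of a simple random walk started from $0$, independent of the loops \cite{ASW19}. By \cite[Proposition 5.3]{ALS20b}, the closure of the cluster has the law of the first passage set inside $\eta_1$ from the height of $\eta_1$ back to $0$. This set is the increasing limit of two-valued sets that are obtained by iterating CLE$_4$ \cite{ASW19,ALS20a}. So its loop around the origin is $\eta_J$, where $J$ is the first return time of the walk to $0$. The two boundaries of the cluster are therefore distributed as $(\eta_1,\eta_J)$ with $J$ independent of the CLE, a case already covered. \qed

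\subsection{Proof of Corollary \ref{c.thick}}
Let $\ell_0$ be the first loop separating $\ell_1$ from $\infty$ in an independent CLE$_\kappa$ outside $\ell_1$. We work modulo scaling and normalize $\CR(\ell_0)=1$. The variable $p_1=e^{-4\pi\ED(\ell_0,\ell_1)}$ is independent of $(\ell_1,\ell_2)$ modulo scaling. By \eqref{e.ARS} it takes arbitrarily small values with positive probability. By Theorem \ref{t.known} (1), after uniformizing the inside of $\ell_0$, the loops $\ell_1$ and $\ell_2$ have the law of $(\eta_1,\eta_{1+j})$. So \eqref{e.two} applies.

On the event $\{p_1\le\epsilon^2\}$, the uniformized loops lie in $4\epsilon\overline\D$ by \cite[Proposition 2.5]{ALS22}. There the uniformizing map distorts distances by a factor $1+O(\epsilon)$, and the Green function of $\D$ is $-\log|z-w|+O(\epsilon^2)$. For a loop in $\D$, $2\pi\ED(\partial\D,\cdot)$ is the minimal Green energy of a probability measure on it, and $-\log\capa$ is the minimal logarithmic energy. Hence $p_{0k}=(1+O(\epsilon))\capa(\ell_k)^2$ for $k=1,2$.

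Take $a=-t$, $b=-s$ and $h=1+s+t$. On this event the integrand in \eqref{e.two} equals
\[
(1+O(\epsilon))\,e^{-2s\vartheta(\ell_1)-2t\vartheta(\ell_2)}.
\]
Condition on $p_2=p$ and on $\{p_1\le\epsilon^2\}$, and let $\epsilon\to0$. On the right side of \eqref{e.two} only the terms with $k=0$ remain, and they are given by Lemma \ref{l.w}. \qed

\subsection{Proof of Corollary \ref{c.tri}}
First let $\varphi_1$ and $\varphi_2$ be independent, with laws $\pi_{p_1}$ and $\pi_{p_2}$, and let $\Phi_0=\varphi_1\circ\varphi_2$. Take only the chords $(0,2)$ and $(0,3)$, with exponents $a\ge0$ and $h-1\ge0$. By \eqref{e.M1}, $M_2$ acts on $W_2=V_{c,h}$ as the scalar
\[
K(h)\sum_{N\ge0}d_N\,K(h+a+N)\,(p_1p_2)^{h+a+N-1}=K(h)\,\E\big[\chi_a(x)\,x^{h-1}\big],\qquad x:=p_1p_2e^{-2\theta},
\]
where $d_N$ is the number of partitions of $N$. Using \eqref{e.JM} for all entries, together with \eqref{e.ratio}, we get
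\[
\E\big[\chi_a(p_{02})\,|\Phi_0'(0)|^{-2}\ip{U(\Phi_0)u}{U(\Phi_0)v}\big]=K(h)\,\E\big[\chi_a(x)\,x^{h-1}\big]\ip uv .
\]
The functions $\chi_a$, $a\in\Z_{\ge0}$, span a dense subspace of $C([0,p_1p_2])$. The case $h=1$, $u=v=e$ shows that $p_{02}$ has the law of $x$. The general case then shows that $\Phi_0$ satisfies \eqref{e.key} conditionally on $p_{02}$. So the defect of $(0,1,2)$ has the law of $\theta$, and given this defect $\Phi_0$ has the law $\pi_{p_{02}}$.

We now show by induction on $n$ that, for independent maps $\varphi_k$ with laws $\pi_{p_k}$, the defects of a triangulation are independent copies of $\theta$. Some triangle has the form $(k-1,k,k+1)$ with $1\le k\le n$, and no other triangle contains the vertex $k$. If $k<n$, condition on its defect, replace $\varphi_k$ and $\varphi_{k+1}$ by their composition, and use the previous paragraph and the induction hypothesis. If $k=n$, its defect is $\frac12\log(p_n/|\varphi_n'(0)|^2)$, which has the law of $\theta$ by \eqref{e.key} with $u=v=e$. The other defects are then those of a triangulation for the first $n-1$ loops, and they do not involve $\varphi_n$. The corollary follows from Proposition \ref{p.structure}. \qed

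\section*{Appendix: proofs of the deterministic lemmas}

\subsection*{Proof of Lemma \ref{l.split}}
The submodule $W'$ generated by the primary vectors is a sum of irreducible Verma modules. So it is a direct sum $\bigoplus_iV_i$ of such modules, with lowest vectors $e_i$. Suppose that $W'\ne W$, and take an eigenvector $w\notin W'$ of minimal weight. Then $L_nw\in W'$ for $n\ge1$. Consider an $e_i$ whose weight is smaller than that of $w$. The form on $V_i$ is non-degenerate, so there is $w_i\in V_i$, of the same weight as $w$, such that $xw$ and $xw_i$ have the same coefficient on $e_i$ for every non-empty product $x$ of operators $L_m$ with $m\ge1$.

For $n\ge1$, the vector $L_n(w-\sum w_i)$ lies in $W'$. Neither it nor its images under such products have a non-zero coefficient on any $e_i$. By non-degeneracy it vanishes. So $w-\sum w_i$ is primary and $w\in W'$, a contradiction. \qed

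\subsection*{Proof of Lemma \ref{l.sew}}
\emph{Bounds.} A small change of $q\ne0$ is a quasiconformal deformation inside the neck whose Beltrami coefficient is holomorphic in $q$. So $F$ and $G$ are holomorphic in $q\neq0$ \cite{AB60}. Let $d(r):=r/(1-r)^2$. By the growth theorem, $G$ is univalent and has no zero on $\{|w|>d(|q|)\}$, and $F$ is univalent and has no pole on $\{|w|<1/d(|q|)\}$. Hence their coefficients of weight $k$ are at most $C_k\,d(|q|)^k$. In particular they are tame and vanish at $q=0$.

Evaluating \eqref{e.neck} at $|z|=|q|^{-1/2}$ shows that $F'(0)/q\to1$ as $q\to0$. So $\Lambda$ is well defined and holomorphic on $\D$, with $\Lambda(0)=0$. For fixed $z$, \eqref{e.neck} then gives $q^{-1}G(qz)\to g(z)$, locally uniformly. With $r=|q|^{1/2}$, the sets $F(\{|w|<1/d(r)\})$ and $G(\{|w|>d(r)\})$ lie on opposite sides of the middle circle of the neck. By \eqref{e.gr}, $|F'(0)|\le d(r)^2$, that is, $\Re\Lambda\le-4\log(1-r)$. By the Borel--Carath\'eodory inequality $\Lambda$ is tame.

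Let $\xi:=f_*(z)$, a holomorphic vector field on $f(\D)$. Define
\[
\gamma(q):=\frac1{2\pi i}\oint_{f(r\partial\D)}\xi\,\Sch G\,dw=\frac1{2\pi i}\oint_{r\partial\D}z\,\Sch(G\circ f)(z)\,dz,\qquad\Gamma(q):=\frac1{12}\int_0^q\gamma(s)\frac{ds}s .
\]
For small $q$ the first contour can be moved to $\{|w|=1/8\}$, where $\Sch G\to0$. So $\gamma(0)=0$. The map $G\circ f$ is univalent on $\{|q|<|z|<1\}$. By the Kraus--Nehari bound, its Schwarzian on $r\partial\D$ is bounded in terms of $|q|$ only. By the maximum principle, $\gamma$ and $\Gamma$ are tame.

\emph{A differential equation.} Let a dot denote $q\partial_q$. The field $\xi_+:=\dot F\circ F^{-1}$ is holomorphic on the image of $F$ and vanishes at $0$. The field $\xi_-:=\dot G\circ G^{-1}$ is holomorphic on the image of $G$ and bounded at $\infty$. By \eqref{e.der}, $B:=R(G)U(F)$ satisfies
\[
\dot B=R(G)\big(T(\xi_+)-T(\xi_-)\big)U(F).
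\]
Differentiating \eqref{e.neck} gives $\xi_+-\xi_-=G_*\xi$ on the neck. So, for small $q$, the coefficient of $L_m$ in $T(\xi_+)-T(\xi_-)$ is $\frac1{2\pi i}\oint(G_*\xi)\,w^{-m-2}dw$, taken along $G(\{|w|=1/8\})$. The Taylor series of $\xi$ converges uniformly on $\{|w|=1/8\}$. Apply \eqref{e.out} to each of its monomials, with the contours moved to this circle, and sum. This is allowed because each entry of $\dot B$ involves finitely many $L_m$. We get $\dot B=(T(\xi)-\frac c{12}\gamma)B$, with entries converging locally uniformly in $q\ne0$. Thus $\tilde B:=e^{c\Gamma}B$ satisfies $q\partial_q\tilde B=T(\xi)\tilde B$. By \eqref{e.in}, $T(\xi)=U(f)L_0U(f)^{-1}$.

\emph{Taylor coefficients.} Fix a vector $v$. By the bounds on the coefficients of $G$, the level $N$ component of $q^{-h}\tilde Bv$ is $O(q^N)$. So $q^{-h}\tilde Bv=\sum_Nq^Nb_N$, where $b_N$ has no component above level $N$. The differential equation says that $U(f)^{-1}b_N$ lies in level $N$. Since $U(f)$ is triangular with unit diagonal, $b_N=U(f)\Pi_Nb_N$, where $\Pi_N$ is the projection on level $N$. As $q\to0$, entry by entry,
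\[
q^{-L_0}\tilde B=e^{c\Gamma}\,R\big(q^{-1}G(q\,\cdot)\big)\,U(F/q)\longrightarrow R(g).
\]
Hence $\Pi_Nb_N=\Pi_NR(g)v$, which proves \eqref{e.sew}.

Finally, apply \eqref{e.sew} to $V_{c,h}$ with $c>1$ and $h>0$. The Taylor coefficients of the entries on the left are polynomials in the coefficients of $f$ and $g$. The $(e,e)$ entry on the right is $q^he^{c\Gamma+h\Lambda}$, so $\Gamma$ and $\Lambda$ have the same property. By Lemma \ref{l.poly} and its reflection, the entries $(e,v)$ and $(v,e)$ give this property for the coefficients of $F$ and $G$. \qed

\subsection*{Proof of Lemma \ref{l.trace}}
Write $\psi=(f,g)$ with $f'(0)=1$, and put $\lambda=\lambda(\psi)$ and $A:=U(\psi)q^{L_0}$. Let $g_m$ be the outer map of $\psi^{(m)}$, with $g_m'(\infty)=1$. Apply Lemma \ref{l.sew} to $f$ and $g_m$, and call the results $F_m$, $G_m$ and $\Lambda_m$. Then $g_{m+1}=\lambda\,G_m\circ g$ and $\lambda(\psi^{(m+1)})/\lambda(\psi^{(m)})=\lambda qe^{\Lambda_m}$. As the central charge is $0$,
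\[
A\,R(g_m)=R(g_{m+1})\,U(\lambda F_m).
\]
The map $g_m$ depends on $q$, but the convergence in \eqref{e.sew} is uniform in $g$. So this is also an identity of power series in $q$.

The function $\Lambda_m$ and the coefficients of $F_m$ and $G_m$ are series in $q$ without constant term, whose terms are polynomials in the coefficients of $f$ and $g_m$. By induction, $g_{m+1}$ and $g_m$ agree modulo $q^m$. So each Taylor coefficient of $g_m$, $F_m$ and $\Lambda_m$ is eventually constant in $m$, and is a polynomial in $\lambda$ and the coefficients of $\psi$. The $\Lambda_m$ are uniformly tame, so they converge locally uniformly to a tame function $\Lambda_\infty$. This proves the existence and the form of $Q$. By \eqref{e.gr}, $|\lambda(\psi^{(m)})|\le|q|^{m-1}$, whence $|Q|\le|q|$.

In the limit we get the formal identity $R^{-1}AR=U(\lambda F_\infty)$, with $R:=R(g_\infty)$. The right side is triangular with diagonal $Q^{L_0}$, so its trace is $\chi_a(Q)$. Neither $R$ nor $R^{-1}$ lowers the level, so the trace of the left side is
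\[
\sum_{N_1\le N_2\le N_3}\tr\big[(R^{-1})_{N_2N_1}A_{N_1N_3}R_{N_3N_2}\big].
\]
The block $A_{N_1N_3}$ is a multiple of $q^{a+N_3}$. Each order in $q$ therefore involves finitely many terms, and we may sum over $N_2$ first. The result is $\tr A$. \qed

\end{document}
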